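\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[inner=3cm,outer=3cm,bottom=3.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\bv}{\mathbf{v}}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

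\begin{document}

\title{Projective degrees and the sharp form of B\'ezout's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which degrees the components of the various dimensions of an algebraic set can have, given the degrees of its equations.
The answer is an explicit nonlinear strengthening of B\'ezout's inequality.
It is always necessary, and it is sufficient once the degrees of the equations are raised by a constant depending only on the dimension of the ambient space.
In large degree, only a fraction $2^n/(n+1)!$ of the sequences allowed by B\'ezout's inequality in $\PP^n$ actually occur.
We also describe, asymptotically, the degrees of all improper intersections of two varieties, and we show that the embedded components of an integrally closed ideal obey the same constraints.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field and $R=\kk[x_0,\ldots,x_n]$.
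Let $V\subsetneq\PP^n$ be the zero set of forms $f_1\in[R]_{\delta_1},\ldots,f_s\in[R]_{\delta_s}$, where $\delta_1\ge\cdots\ge\delta_s\ge1$.
Zero forms are allowed, so we may assume that $s\ge n$.
Let $v_k$ be the sum of the degrees of the irreducible components of $V$ of codimension $k$.
We call $\bv=(v_1,\ldots,v_n)$ the \emph{degree sequence} of $V$.
The refined B\'ezout inequality says that
\begin{equation}\label{eq_bezout}
\frac{v_1}{\delta_1}+\frac{v_2}{\delta_1\delta_2}+\cdots+\frac{v_n}{\delta_1\cdots\delta_n}\;\le\;1.
\end{equation}

Inequalities of this kind go back to Fulton, MacPherson and Lazarsfeld \cite[\S 12.3]{Fulton} and to St\"uckrad and Vogel \cite{Vogel}.
For further versions, see \cite{HHPS,Lazard}.
Cutkosky, Ein and Lazarsfeld \cite[Proposition A]{CEL} proved one that includes the embedded components of an integrally closed ideal.
Complete intersections attain all the nonzero vertices of the simplex defined by \eqref{eq_bezout}, so no better linear upper bound exists.
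There are also exact formulas for the number of solutions lying outside an excess locus (see \cite[Chapter 9]{Fulton} and \cite{CEU,Mondal,Rodriguez}), but they require much more information than the degrees of its components.

In this paper we ask which sequences $\bv$ actually occur.
Our approach is through the \emph{projective degrees} of rational maps, which Cid-Ruiz \cite{CidRuiz} studied as mixed multiplicities of Rees algebras and computed for two families of Cohen--Macaulay base ideals.
Here the base ideal is arbitrary, and the main point is the interaction between its components of different dimensions.

Set $\bd=(\delta_1,\ldots,\delta_n)$, and let $\ell$ be the last index with $v_\ell\neq0$.
We say that $\bv$ is \emph{$\bd$-admissible} if the recursion
\begin{equation}\label{eq_recursion}
\rho_0=0,\qquad
\rho_k=\rho_{k-1}+\frac{v_k}{(\delta_1-\rho_1)\cdots(\delta_{k-1}-\rho_{k-1})}
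\end{equation}
gives $\rho_k<\delta_k$ for $1\le k<\ell$ and $\rho_\ell\le\delta_\ell$ (see Definition~\ref{def_adm}).
Our main result says that this condition characterizes degree sequences, up to an additive constant in the degrees of the equations.

\begin{headthm}[Theorem~\ref{thm_necessary}, Theorem~\ref{thm_sufficient}]\label{thmA}
Let $\delta_1\ge\cdots\ge\delta_n\ge1$ be integers, let $\mathbf 0\ne\bv\in\NN^n$, and set $C=2^{n^2+1}$.
\begin{enumerate}
\item[(I)] {\rm[Necessity]} If $\bv$ is the degree sequence of the zero set in $\PP^n$ of forms whose $n$ largest degrees are $\delta_1,\ldots,\delta_n$, then $\bv$ is $\bd$-admissible.
\item[(II)] {\rm[Sufficiency]} If $\bv$ is $\bd$-admissible, then it is the degree sequence of the zero set in $\PP^n$ of $n$ forms of degrees $\delta_1+C,\ldots,\delta_n+C$.
If the numbers $\rho_k$ are integers, this holds with $C=0$.
\end{enumerate}
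\end{headthm}

Part (I) is proved on any projective variety, with the components weighted by their Samuel multiplicities.
In part (II) all the components can be taken to be linear spaces, so the theorem also describes the possible \emph{numbers} of components of each dimension.
The constant cannot be dropped in general (Example~\ref{ex_line}), and we do not determine its optimal value.

As an illustration, take equations of degree $\delta$ in $\PP^4$ with no common factor, and put $w=\delta^2-v_2$.
If there are isolated solutions, then $v_3<w^2/\delta$ and
$$
v_4\;\le\;\frac1w\Big(\frac{w^2}{\delta}-v_3\Big)^2,
$$
whereas \eqref{eq_bezout} only gives $v_4\le\delta^2w-\delta v_3$.

The next theorem measures the difference in all dimensions.
Let $\Omega_n\subset\RR^n$ be the image of the simplex $\{0=\rho_0\le\rho_1\le\cdots\le\rho_n\le1\}$ under the map with coordinates $(\rho_k-\rho_{k-1})\prod_{j<k}(1-\rho_j)$ for $1\le k\le n$.

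\begin{headthm}[Corollary~\ref{cor_count}, Corollary~\ref{cor_two}]\label{thmB}
The following statements hold:
\begin{enumerate}
\item[(i)] As $\delta\to\infty$, the number of degree sequences of algebraic sets defined in $\PP^n$ by forms of degree $\delta$ is asymptotic to
$$
\frac{2^n}{n!\,(n+1)!}\;\delta^{n(n+1)/2}.
$$
This is a fraction $2^n/(n+1)!$ of the number allowed by \eqref{eq_bezout}.
\item[(ii)] Consider all pairs of irreducible subvarieties $Y_1,Y_2$ of projective spaces with $\dim(Y_1\cap Y_2)<n$.
Let $u_i$ be the total degree of the $i$-dimensional components of $Y_1\cap Y_2$.
Then the closure of the set of vectors
$$
\frac{(u_{n-1},\ldots,u_0)}{\deg(Y_1)\deg(Y_2)}
$$
is exactly $\Omega_n$.
\end{enumerate}
\end{headthm}

Projective degrees are log-concave by the Khovanskii--Teissier inequalities.
Huh \cite{Huh} showed that, up to a multiple, log-concavity without internal zeros characterizes the multidegrees of irreducible subvarieties of a product of two projective spaces.
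Aluffi \cite{Aluffi} used log-concavity to constrain Segre classes.
The mechanism behind Theorem~\ref{thmA} is that the components of each dimension force a gap in one of these inequalities.
For rational maps, the gap also accounts for embedded components.

Let $\FF:\PP^n\dashrightarrow\PP^{s-1}$ be given by forms of degree $\delta$, which generate an ideal sheaf $\II$.
Let $d_0(\FF),\ldots,d_n(\FF)=1$ be its projective degrees, indexed as in \cite{CidRuiz}.
Let $a_k$ be the arithmetic degree in codimension $k$ of the integral closure $\overline\II$ (see Setup~\ref{setup_embedded}).

\begin{headthm}[Theorem~\ref{thm_embedded}]\label{thmC}
For $0\le i\le n-2$ we have
$$
d_{i+1}(\FF)^2-d_i(\FF)\,d_{i+2}(\FF)\;\ge\;a_{n-i}\;d_{i+2}(\FF).
$$
Moreover, $(a_1,\ldots,a_n)$ is $(\delta,\ldots,\delta)$-admissible.
\end{headthm}

The paper is organized as follows.
Section~\ref{sect2} collects the elementary properties of admissible sequences.
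Section~\ref{sect3} proves necessity.
Section~\ref{sect4} proves sufficiency and deduces Theorem~\ref{thmB}.
Section~\ref{sect5} treats embedded components.

\section{Admissible sequences}\label{sect2}

In this section, $\bd=(\delta_1,\ldots,\delta_n)$ is a nonincreasing sequence of nonnegative real numbers.
Vectors are compared componentwise, and empty products equal $1$.

\begin{definition}\label{def_adm}
Let $\mathbf 0\neq\bv\in\RR_{\ge0}^n$, and let $\ell$ be the last index with $v_\ell\ne0$.
We say that $\bv$ is \emph{$\bd$-admissible} if there are real numbers $0=\rho_0\le\rho_1\le\cdots\le\rho_\ell\le\delta_\ell$ such that
$$
v_k=(\rho_k-\rho_{k-1})\prod_{j=1}^{k-1}(\delta_j-\rho_j)\qquad\text{for }1\le k\le\ell .
$$
The zero vector is also declared to be admissible.
\end{definition}

Since $v_\ell>0$, the factors $\delta_j-\rho_j$ with $j<\ell$ are positive.
Thus the $\rho_k$ are unique and are computed by \eqref{eq_recursion}.
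The set of $(1,\ldots,1)$-admissible vectors is $\Omega_n$.
For $\delta>0$, a vector $\bv$ is $(\delta,\ldots,\delta)$-admissible if and only if $(v_1/\delta,\ldots,v_n/\delta^n)\in\Omega_n$.

\begin{remark}
Admissibility implies \eqref{eq_bezout}.
Indeed, the bound $\rho_k-\rho_{k-1}\le\rho_k$ gives a telescoping sum
$$
\sum_{k=1}^\ell\frac{v_k}{\delta_1\cdots\delta_k}
\;\le\;\sum_{k=1}^\ell\frac{\rho_k}{\delta_k}\prod_{j=1}^{k-1}\Big(1-\frac{\rho_j}{\delta_j}\Big)
\;=\;1-\prod_{j=1}^{\ell}\Big(1-\frac{\rho_j}{\delta_j}\Big)\;\le\;1.
$$
\end{remark}

To check admissibility, it is enough to have inequalities in place of equalities.

\begin{lemma}\label{lem_compare}
Let $\bv$ and $\ell$ be as in Definition~\ref{def_adm}, and let $\bd'\le\bd$ be nonincreasing.
Suppose that $0=\mu_0\le\mu_1\le\cdots\le\mu_\ell\le\delta'_\ell$ and
$$
v_k\le(\mu_k-\mu_{k-1})\prod_{j=1}^{k-1}(\delta'_j-\mu_j)\qquad\text{for }1\le k\le\ell .
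$$
Then $\bv$ is $\bd$-admissible.
In particular, admissibility is preserved by decreasing $\bv$ and by increasing $\bd$.
\end{lemma}

\begin{proof}
As $v_\ell>0$, we have $\mu_j<\delta_j'$ for $1\le j<\ell$.
Let $k\le\ell$, and suppose that \eqref{eq_recursion} has produced $\rho_j\le\mu_j$ for all $j<k$.
Then
$$
\prod_{j=1}^{k-1}(\delta_j-\rho_j)\ge\prod_{j=1}^{k-1}(\delta'_j-\mu_j)>0.
$$
Hence $\rho_k$ is defined and $0\le\rho_k-\rho_{k-1}\le\mu_k-\mu_{k-1}$, which gives $\rho_k\le\mu_k$.
By induction, $\rho_\ell\le\mu_\ell\le\delta_\ell$.
\end{proof}

\begin{lemma}\label{lem_volume}
The volume of $\Omega_n$ is $\dfrac{2^n}{n!\,(n+1)!}$.
\end{lemma}

\begin{proof}
Put $\lambda_j=1-\rho_j$.
The map defining $\Omega_n$ is triangular, is injective on the interior of the simplex, and has Jacobian $\prod_j\lambda_j^{n-j}$.
Integrating over $1\ge\lambda_1\ge\cdots\ge\lambda_n\ge0$, in the order $\lambda_n,\ldots,\lambda_1$, gives $\prod_{j=1}^n\binom{j+1}{2}^{-1}$.
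\end{proof}

\section{Degrees of components via the Hodge index theorem}\label{sect3}

Here we prove part (I) of Theorem~\ref{thmA}.
Varieties are reduced and irreducible, and no assumption is made on their singularities or on the characteristic.

\begin{setup}\label{setup_main}
Let $X\subset\PP^N_\kk$ be a projective variety of dimension $n\ge1$.
Let $f_1,\ldots,f_s$ be forms of degrees $\delta_1\ge\cdots\ge\delta_s\ge1$, with $s\ge n$, that generate a nonzero ideal sheaf $\II\subset\OO_X$.
For an irreducible component $Z$ of $V(\II)$, let $e_Z$ be the Samuel multiplicity of $\II\OO_{X,Z}$.
Set
$$
e_k:=\sum_{\operatorname{codim}_X Z=k}e_Z\deg(Z).
$$
Let $\pi:\Gamma\to X$ be the blow-up of $\II$, let $E$ be its exceptional divisor, and let $H$ be the pull-back of the hyperplane class.
Set
$$
L_k:=\delta_kH-E,\qquad w_k:=\big(L_1\cdots L_k\cdot H^{n-k}\big),\qquad w_0:=\deg(X).
$$
\end{setup}

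When all the degrees are equal, $\Gamma$ is the graph of the rational map $\FF=(f_1:\cdots:f_s)$ and $w_k=d_{n-k}(\FF)$.
When they are not, the classes $L_k$ need not be nef.
However, each $L_k$ becomes globally generated after cutting by the previous ones.
We make these cuts with generic forms, as in the St\"uckrad--Vogel algorithm \cite{Vogel}.

Let $h_1,\ldots,h_n$ be linear forms, and for $1\le j\le n$ let
$$
F_j=\sum_{m=j}^s u_{jm}f_m,
$$
where $u_{jm}$ is a form of degree $\delta_j-\delta_m$.
We take all the coefficients of the $h_i$ and the $u_{jm}$ to be independent variables, and we let $K$ be the field that they generate over $\kk$.
Each $F_j$ induces a section of $\OO(L_j)$ on $\Gamma_K$.
For $i+j\le n$, let $W_{i,j}\subset\Gamma_K$ be the zero scheme of the sections $h_1,\ldots,h_i,F_1,\ldots,F_j$.

\begin{lemma}\label{lem_generic}
The following statements hold:
\begin{enumerate}
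\item[(i)] If $W_{i,j}$ is not empty, then it is integral of dimension $n-i-j$ and is not contained in $E$.
For $j\ge1$, it is an effective Cartier divisor of class $L_j$ on $W_{i,j-1}$.
\item[(ii)] The projections $W_{i,0}\to\Gamma$ and $X_K\cap V(h_1,\ldots,h_i)\to X$ are locally given by localizations of polynomial extensions.
The preimage of a subvariety $D$ is integral or empty, and it has class $H^i\cap[D_K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a variety over any field, and let $\sigma_1,\ldots,\sigma_p$ generate a line bundle on $W$.
The subscheme $\{\sum t_m\sigma_m=0\}\subset W\times\mathbb A^p$ is a vector bundle over $W$.
Its generic fiber over $\mathbb A^p$ is therefore either empty or an integral Cartier divisor that dominates $W$.
Applying this to $h_1,\ldots,h_i$, both on the ambient variety and on $D$, gives (ii) and the case $j=0$ of (i).
Adjoining the unused variables to the ground field preserves integrality.

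Each $u_{mm}$ is a nonzero scalar, so $F_1,\ldots,F_{j-1},f_j,\ldots,f_s$ generate $\II$.
Hence the sections $f_m$ of $\OO(\delta_mH-E)$ with $m\ge j$ have no common zero on $W_{i,j-1}$.
Their products with the monomials of degree $\delta_j-\delta_m$ thus generate $\OO(L_j)$ on $W_{i,j-1}$.
Since $F_j$ is the generic linear combination of these products, (i) follows by induction on $j$.
\end{proof}

We need two classical inequalities over the field $K$.

\begin{lemma}\label{lem_hodge}
Let $Y$ be an integral projective scheme of dimension $k\ge2$ over a field.
Let $H$ and $P$ be $\RR$-Cartier classes on $Y$, with $H$ nef.
If $k=2$, or if $P$ is nef, then
$$
(P^k)\,(P^{k-2}\cdot H^2)\le(P^{k-1}\cdot H)^2.
$$
\end{lemma}

\begin{proof}
Over an algebraically closed field, this is the Hodge index theorem on a resolution of $Y$ when $k=2$, and the Khovanskii--Teissier inequality when $P$ is nef (see \cite[\S 1.6]{Lazarsfeld}).
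Both hold in every characteristic.
In general, the geometric components of $Y$ are conjugate.
So all the intersection numbers above are the same positive multiple of those on one reduced geometric component.
\end{proof}

The key step is the following proposition.

\begin{proposition}\label{prop_key}
Assume Setup~\ref{setup_main}.
Then the following statements hold:
\begin{enumerate}
\item[(i)] All the $w_k$ are nonnegative. If $e_k>0$, then $w_0,\ldots,w_{k-1}$ are positive.
\item[(ii)] $w_1+e_1=\delta_1w_0$.
\item[(iii)] For $2\le k\le n$,
$$
w_{k-2}\,\big(w_k+e_k+(\delta_{k-1}-\delta_k)\,w_{k-1}\big)\;\le\;w_{k-1}^2.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $1\le k\le n$, and write the cycle of $E$ as $\sum_Dm_D[D]$.
If $Z$ is a component of $V(\II)$ of codimension $k$, then $e_Z$ is the coefficient of $[Z]$ in the Segre class of $V(\II)$ in $X$ (see \cite[\S 4.3 and Example 4.3.4]{Fulton}).
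In other words,
\begin{equation}\label{eq_samuel}
\sum_{\pi(D)=Z}m_D\,\pi_*\big((-E)^{k-1}\cap[D]\big)=e_Z[Z].
\end{equation}
For $k=1$ this gives $(E\cdot H^{n-1})=e_1$, which is (ii).

Let $W=W_{n-k,0}$ and $\Lambda=V(h_1,\ldots,h_{n-k})$.
The components $Z$ of codimension $k$ meet $\Lambda$ in a finite set $\Sigma$.
If $\pi(D)\ne Z$, then $\pi(D)\cap Z$ has dimension less than $n-k$, and so it misses $\Lambda$.
Therefore the part $B$ of $E\cap W$ lying over $\Sigma$ is open and closed in $E\cap W$.
In particular, $B$ is an effective Cartier divisor on $W$, and
$$
\OO(H)|_B\cong\OO_B,\qquad \OO(L_j)|_B\cong\OO(-E)|_B\cong\OO(-B)|_B.
$$
By Lemma~\ref{lem_generic}(ii), the cycle $[B]$ is the sum of the $m_D[D_K\cap W]$ for which $\pi(D)$ is a component of codimension $k$.
Hence \eqref{eq_samuel} gives $\deg\big((-E)^{k-1}\cap[B]\big)=e_k$.
On $W$ we thus have
\begin{equation}\label{eq_B}
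(L_1\cdots L_{k-1}\cdot B)=e_k .
\end{equation}

(i) By Lemma~\ref{lem_generic}(i), $w_j=0$ if $W_{0,j}$ is empty.
Otherwise $W_{0,j}$ maps birationally to its image in $X_K$, and $w_j>0$ is the degree of that image.
If $e_k>0$, then $W_{n-k,k-1}\neq\emptyset$ by \eqref{eq_B}, and so $W_{0,j}\ne\emptyset$ for all $j<k$.

(iii) We may assume that $w_{k-2}>0$.
Then $S=W_{n-k,k-2}$ is an integral surface of class $L_1\cdots L_{k-2}$ in $W$.
Intersection numbers on $S$ are given by
\begin{gather*}
H^2=w_{k-2},\qquad H\cdot L_{k-1}=w_{k-1},\qquad L_{k-1}^2=w_k+(\delta_{k-1}-\delta_k)w_{k-1},\\
H\cdot B=0,\qquad L_{k-1}\cdot B=e_k,\qquad B^2=-e_k.
\end{gather*}
For $P=L_{k-1}+B$ we get $P\cdot H=w_{k-1}$ and $P^2=L_{k-1}^2+e_k$.
The claim now follows from Lemma~\ref{lem_hodge} applied on $S$.
\end{proof}

\begin{theorem}\label{thm_necessary}
Assume Setup~\ref{setup_main}.
Then $(e_1,\ldots,e_n)/\deg(X)$ is $(\delta_1,\ldots,\delta_n)$-admissible.
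The same holds if the components are counted without multiplicities.
\end{theorem}

\begin{proof}
We may assume that $V(\II)\ne\emptyset$.
Let $\ell$ be the last index with $e_\ell>0$.
By Proposition~\ref{prop_key}(i), we can define
$$
\mu_0=0,\qquad \mu_k=\delta_k-\frac{w_k}{w_{k-1}}\quad\text{for }1\le k\le\ell,
$$
and we have $\mu_\ell\le\delta_\ell$.
Dividing Proposition~\ref{prop_key}(ii) by $w_0$ and Proposition~\ref{prop_key}(iii) by $w_{k-2}w_{k-1}$, we obtain
$$
\mu_k-\mu_{k-1}\;\ge\;\frac{e_k}{w_{k-1}}\;\ge\;0\qquad\text{for }1\le k\le\ell.
$$
Since $w_{k-1}=\deg(X)\prod_{j=1}^{k-1}(\delta_j-\mu_j)$, both assertions follow from Lemma~\ref{lem_compare}.
\end{proof}

\section{Algebraic sets with a prescribed degree sequence}\label{sect4}

We now prove part (II) of Theorem~\ref{thmA}.
Our equations have the nested shape of the generators of a lexicographic ideal (compare \cite{ReevesStillman}), with plane curves in the place of the linear factors.
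We control the degree sequence by prescribing how these curves ramify over a line.

\begin{setup}\label{setup_construction}
Write the coordinates of $\PP^n$ as $x_1,\ldots,x_{n-1},y,z$, and let $1\le\ell\le n$.
Let $T_1,\ldots,T_\ell\subset\kk$ be pairwise disjoint finite sets.
Let $p_k\in\kk[y,z]$ be a product of positive powers of the forms $y-tz$ with $t\in T_k$.
For $1\le j<\ell$, let $g_j\in\kk[x_j,y,z]$ be a form of degree $\lambda_j\ge1$ in which $x_j^{\lambda_j}$ has coefficient $1$.
Let $N_j(t)$ be the number of distinct roots of $g_j(x_j,t,1)$.
Set
$$
f_k=p_1\cdots p_k\,g_k\ \ (k<\ell),\qquad f_\ell=p_1\cdots p_\ell,\qquad f_k=0\ \ (\ell<k\le n).
$$
\end{setup}

\begin{lemma}\label{lem_count}
The irreducible components of $V(f_1,\ldots,f_n)$ are linear spaces of codimension at most $\ell$.
For $k\le\ell$, the number of those of codimension $k$ is
$$
\sum_{t\in T_k}N_1(t)\cdots N_{k-1}(t).
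$$
\end{lemma}

\begin{proof}
At a common zero of the $f_k$, some $p_k$ vanishes, and for the least such $k$ we have $g_1=\cdots=g_{k-1}=0$.
Conversely, all the forms vanish on $V(g_1,\ldots,g_{k-1},p_k)$.
Hence the zero set is the union of the linear spaces
$$
\{y=tz,\ x_1=c_1z,\ \ldots,\ x_{k-1}=c_{k-1}z\},
$$
where $1\le k\le\ell$, $t\in T_k$ and $g_j(c_j,t,1)=0$.
Any point with $z\neq0$ of such a space determines $t$, and hence also $k$ and the $c_j$.
So none of these spaces is contained in another.
\end{proof}

The next lemma prescribes the size of a few fibers without raising the degree of the curve.

\begin{lemma}\label{lem_interpolate}
Let $b,\lambda\ge1$, and let $T\subset\kk$ have at most $b$ elements.
For each $t\in T$, let $N(t)$ be an integer with $N(t)=1$ or $b<N(t)\le\lambda$.
Then there is a form $g\in\kk[x,y,z]$ of degree $\lambda$, in which $x^\lambda$ has coefficient $1$, such that $g(x,t,1)$ has exactly $N(t)$ distinct roots for every $t\in T$.
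\end{lemma}

\begin{proof}
If $N(t)=1$, set $P_t=x^\lambda$.
Otherwise, let $m=N(t)-1\ge b$ and set
$$
P_t=\begin{cases}
x^{\lambda-m}(x^m-1)&\text{if }m\ne0\text{ in }\kk,\\
x^{\lambda-m}(x^m-x-1)&\text{if }m=0\text{ in }\kk.
\end{cases}
$$
The second factor has $m$ distinct nonzero roots, and $\lambda-m\ge1$.
Thus, in all cases, $P_t$ is monic of degree $\lambda$ with exactly $N(t)$ distinct roots, and $P_t-x^\lambda$ has no term of degree greater than $\lambda-b+1$.
The polynomial
$$
x^\lambda+\sum_{t\in T}\big(P_t(x)-x^\lambda\big)\prod_{t'\in T\setminus\{t\}}\frac{y-t'}{t-t'}
$$
has total degree $\lambda$ and restricts to $P_t$ at $y=t$.
Let $g$ be its homogenization.
\end{proof}

\begin{theorem}\label{thm_sufficient}
Let $\delta_1\ge\cdots\ge\delta_n\ge1$ be integers, and let $\mathbf0\ne\bv\in\NN^n$ be $\bd$-admissible.
Set $C=2^{n^2+1}$.
Then there are forms $f_k\in[R]_{\delta_k+C}$, for $1\le k\le n$, whose zero set has exactly $v_k$ irreducible components of codimension $k$ for every $k$, all of them linear spaces.
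If the numbers $\rho_k$ of Definition~\ref{def_adm} are integers, the same holds with $C=0$.
\end{theorem}

\begin{proof}
Let $\ell$ and $\rho_0,\ldots,\rho_\ell$ be as in Definition~\ref{def_adm}.
We use Setup~\ref{setup_construction}.

Suppose first that the $\rho_k$ are integers.
Let $g_j$ be a product of $\delta_j-\rho_j$ distinct forms $x_j-cz$, and let $T_k$ have $\rho_k-\rho_{k-1}$ elements.
Take $p_k$ squarefree for $k<\ell$, and take $p_\ell$ of degree $\delta_\ell-\rho_{\ell-1}$.
Then $f_k\in[R]_{\delta_k}$, and Lemma~\ref{lem_count} gives the result.

In general, set $M=\binom n2$ and $A=2^M(M+1)$.
Since $n+1\le2^n$ and $A+1\le2^{2M+1}$, we have $(n+1)(A+1)\le C$.

\smallskip
\emph{Step 1: the degrees.}
For $1\le k\le\ell$, set $r_k=\lceil\rho_k-\rho_{k-1}\rceil+A$ if $v_k>0$, and $r_k=0$ otherwise.
Set $\lambda_k=\delta_k+C-(r_1+\cdots+r_k)$.
As $r_1+\cdots+r_k\le\rho_k+n(A+1)$, we have
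\begin{equation}\label{eq_lambda}
\lambda_k\;\ge\;(\delta_k-\rho_k)+A+1\;>\;A .
\end{equation}
Let $D_j=\lambda_1\cdots\lambda_j$ and $D_0=1$.
By successive divisions with remainder, write
\begin{equation}\label{eq_digits}
v_k=q_kD_{k-1}+\sum_{j=1}^{k-1}c_{kj}D_{j-1},\qquad 0\le c_{kj}<\lambda_j .
\end{equation}
By \eqref{eq_lambda} we have $v_k\le(\rho_k-\rho_{k-1})D_{k-1}$, and so $q_k\le\rho_k-\rho_{k-1}$.

\smallskip
\emph{Step 2: small and large digits.}
There are at most $M$ digits $c_{kj}$.
Start with $b=M+1$.
As long as some unmarked digit $c_{kj}$ is at most $b$, mark it and replace $b$ by $b+c_{kj}$.
Each step at most doubles $b$.
When the process stops, we have $b\le A$, the marked digits add up to $b-M-1$, and every unmarked digit exceeds $b$.

\smallskip
\emph{Step 3: the curves.}
We choose distinct elements $t\in\kk$ and prescribe the vector $(N_1(t),\ldots,N_{\ell-1}(t))$ at each of them, as follows.
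\begin{itemize}
\item For each marked digit $c_{kj}$, put $c_{kj}$ elements in $T_k$, each with the vector $(\lambda_1,\ldots,\lambda_{j-1},1,\ldots,1)$.
\item For each unmarked digit $c_{kj}$, put one element in $T_k$, with the vector $(\lambda_1,\ldots,\lambda_{j-1},c_{kj},1,\ldots,1)$.
\item Choose one further element $t_0$, belonging to no $T_k$, with the vector $(\lambda_1,\ldots,\lambda_{\ell-1})$.
\end{itemize}
We have chosen at most $(b-M-1)+M+1=b$ elements.
By Step 2 and \eqref{eq_lambda}, each prescribed value $N_j(t)$ either equals $1$ or satisfies $b<N_j(t)\le\lambda_j$.
So Lemma~\ref{lem_interpolate} provides forms $g_1,\ldots,g_{\ell-1}$ with these values.

The discriminant of $g_j(x_j,t,1)$ does not vanish at $t=t_0$.
Hence all but finitely many $t\in\kk$ satisfy $N_j(t)=\lambda_j$ for every $j$.
Add $q_k$ new elements of this kind to $T_k$, keeping the sets disjoint.
By construction, the sum in Lemma~\ref{lem_count} equals the right-hand side of \eqref{eq_digits}, that is, $v_k$.

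Finally, $T_k=\emptyset$ if $v_k=0$, and $1\le|T_k|\le q_k+b\le r_k$ otherwise.
By repeating factors, we can take $p_k$ of degree $r_k$ for $k<\ell$, and $p_\ell$ of degree $r_\ell+\lambda_\ell$.
Then $f_k\in[R]_{\delta_k+C}$ for all $k$.
\end{proof}

\begin{example}\label{ex_line}
Some constant is needed.
Let $n=3$ and $\bd=(\delta,\delta,\delta)$ with $\delta\ge3$.
The sequence $(0,1,v_3)$ is admissible for $v_3\le\delta^3-2\delta$.
However, a curve of degree one is a line, and the forms of degree $\delta$ vanishing on it embed the blow-up of the line as a threefold of degree $\delta^3-3\delta+2$.
The isolated solutions are isolated points of a linear section of this threefold.
Hence $v_3\le\delta^3-3\delta+2<\delta^3-2\delta$.
\end{example}

\subsection{Equations of the same degree}
For $\mathbf 0\ne\bv\in\NN^n$, let $\delta^*(\bv)$ be the infimum of the real numbers $\delta$ for which $\bv$ is $(\delta,\ldots,\delta)$-admissible.

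\begin{corollary}
Let $\delta(\bv)$ be the least integer $\delta$ such that $\bv$ is the degree sequence of an algebraic set defined in $\PP^n$ by any number of forms of degree $\delta$.
Then
$$
\delta^*(\bv)\;\le\;\delta(\bv)\;\le\;\delta^*(\bv)+2^{n^2+1}+1.
$$
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{thm_necessary}.
For the upper bound, use Lemma~\ref{lem_compare} and apply Theorem~\ref{thm_sufficient} with every $\delta_k$ equal to $\lfloor\delta^*(\bv)\rfloor+1$.
\end{proof}

\begin{corollary}\label{cor_count}
The number of degree sequences of algebraic sets defined in $\PP^n$ by forms of degree $\delta$ is asymptotic to $\frac{2^n}{n!(n+1)!}\,\delta^{n(n+1)/2}$.
The number of solutions $\bv\in\NN^n$ of \eqref{eq_bezout} is asymptotic to $\frac1{n!}\,\delta^{n(n+1)/2}$.
\end{corollary}

\begin{proof}
Let $\alpha(\delta)$ be the number of $\bv\in\NN^n$ with $(v_1/\delta,\ldots,v_n/\delta^n)\in\Omega_n$.
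By Lemma~\ref{lem_compare}, the corresponding boxes $\prod_k\big[v_k/\delta^k,(v_k+1)/\delta^k\big)$ cover $\Omega_n$.
They also lie within distance $\sqrt n/\delta$ of the compact set $\Omega_n$.
Hence $\alpha(\delta)\sim\operatorname{vol}(\Omega_n)\,\delta^{n(n+1)/2}$.
By Theorems~\ref{thm_necessary} and~\ref{thm_sufficient}, the number of degree sequences lies between $\alpha(\delta-C)-1$ and $\alpha(\delta)$.
So the first claim follows from Lemma~\ref{lem_volume}.
The second is the same count for the standard simplex.
\end{proof}

\begin{corollary}\label{cor_two}
Let $Y_1,Y_2\subset\PP^N$ be subvarieties with $\dim(Y_1\cap Y_2)<n$, and let $u_i$ be the total degree of the $i$-dimensional components of $Y_1\cap Y_2$.
Then
$$
\frac{(u_{n-1},\ldots,u_0)}{\deg(Y_1)\deg(Y_2)}\in\Omega_n.
$$
As $N$, $Y_1$ and $Y_2$ vary, these vectors are dense in $\Omega_n$.
\end{corollary}

\begin{proof}
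The ruled join of $Y_1$ and $Y_2$ is a subvariety of $\PP^{2N+1}$ of degree $\deg(Y_1)\deg(Y_2)$.
The linear equations of the diagonal cut out on it a proper closed subset that is a linearly embedded copy of $Y_1\cap Y_2$.
We apply Theorem~\ref{thm_necessary} with all $\delta_k=1$.
Inserting or deleting initial zeros does not affect $(1,\ldots,1)$-admissibility, so the first claim follows.

The nonzero points of $\Omega_n$ given by rational $\rho_k$ are dense.
Take such a point, and let $\delta$ be a common denominator of its $\rho_k$.
By the last statement of Theorem~\ref{thm_sufficient}, the point equals $(v_1/\delta,\ldots,v_n/\delta^n)$ for the degree sequence $\bv$ of the zero set of $n$ forms of degree $\delta$.
Let $Y_1$ be the $\delta$-th Veronese embedding of $\PP^n$, and let $Y_2$ be the linear space defined by these forms.
Then $\deg(Y_1)\deg(Y_2)=\delta^n$ and $u_{n-k}=\delta^{n-k}v_k$, which gives the chosen point.
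\end{proof}

\section{Embedded components and projective degrees}\label{sect5}

For arbitrary ideals, the degrees of the embedded components satisfy no singly exponential bound \cite{BayerMumford}.
In this section we show that, for integrally closed ideals, they satisfy the same constraints as the irreducible components.
As in \cite{CEL}, only the nefness of $\delta H-E$ is needed.

\begin{setup}\label{setup_embedded}
Let $X\subset\PP^N_\kk$ be a projective variety of dimension $n\ge1$, and let $\II\subset\OO_X$ be a nonzero ideal sheaf with integral closure $\overline\II$.
Let $E$ be the exceptional divisor of the blow-up of $\II$, and let $\delta>0$ be a real number such that $\delta H-E$ is nef.
This holds, for instance, if $\II$ is generated by forms of degree at most $\delta$.
Set $w_k:=\big((\delta H-E)^k\cdot H^{n-k}\big)$.
The \emph{arithmetic degree} of $\overline\II$ in codimension $k$ is
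$$
a_k:=\sum_{\operatorname{codim}_XZ=k}\operatorname{length}\Big(\mathrm H^0_{\mathfrak m_Z}\big(\OO_{X,Z}/\overline\II\OO_{X,Z}\big)\Big)\deg(Z),
$$
where $Z$ runs over the subvarieties of $X$.
\end{setup}

The following lemma compares colength with the loss of degree.
Its proof uses a maximal chain of integrally closed ideals; such chains were studied by Watanabe \cite{Watanabe}.

\begin{lemma}\label{lem_chain}
Let $Y$ be an integral projective scheme of dimension $k\ge1$ over a field $K$, with hyperplane class $H$.
For a nonzero ideal sheaf $\JJ$ with exceptional divisor $E_\JJ$, set $\nu(\JJ)=\big((\delta H-E_\JJ)^k\big)$.
If $\JJ'\subset\JJ$ are nonzero integrally closed ideal sheaves and $\JJ/\JJ'$ has finite support, then
$$
\nu(\JJ)-\nu(\JJ')\;\ge\;\dim_K\mathrm H^0(Y,\JJ/\JJ').
$$
\end{lemma}

\begin{proof}
Both sides are additive along chains.
So we may assume that $\JJ'\ne\JJ$ and that no integrally closed ideal sheaf lies strictly between them.
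Then $\JJ/\JJ'$ is supported at a single point $y$, and $\JJ'_y+(g)$ is a reduction of $\JJ_y$ for every $g\in\JJ_y\setminus\JJ'_y$.

On the blow-up $Y'$ of $\JJ$, write $\JJ'\OO_{Y'}=\mathfrak b\cdot\OO_{Y'}(-E_\JJ)$.
Recall that a subideal of $\JJ$ is a reduction if and only if it generates $\OO_{Y'}(-E_\JJ)$ (see \cite[\S 8.2]{HunekeSwanson}).
Hence $V(\mathfrak b)$ is a nonempty closed subset of the fiber over $y$, and every $g\in\JJ_y\setminus\JJ'_y$ gives a section of $\OO(-E_\JJ)$ with no zero on $V(\mathfrak b)$.
Since $\OO(-E_\JJ)$ is ample on the fiber, $V(\mathfrak b)$ is finite.
Moreover, evaluation at any $x\in V(\mathfrak b)$ embeds $\JJ_y/\JJ'_y$ into the residue field $\kappa(x)$ as a $K$-vector space.

Blowing up the zero-dimensional scheme defined by $\mathfrak b$ gives
$$
\nu(\JJ)-\nu(\JJ')=\sum_{x\in V(\mathfrak b)}e(\mathfrak b_x)\,[\kappa(x):K].
$$
Each term of this nonempty sum is at least $\dim_K(\JJ_y/\JJ'_y)$.
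\end{proof}

\begin{theorem}\label{thm_embedded}
Assume Setup~\ref{setup_embedded}.
Then the following statements hold:
\begin{enumerate}
\item[(i)] $w_1+a_1\le\delta w_0$, and $w_{k-2}(w_k+a_k)\le w_{k-1}^2$ for $2\le k\le n$.
\item[(ii)] $(a_1,\ldots,a_n)/\deg(X)$ is $(\delta,\ldots,\delta)$-admissible.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Fix $1\le k\le n$, and let $Y=X_K\cap V(h_1,\ldots,h_{n-k})$ be the generic linear section of Lemma~\ref{lem_generic}(ii).
Integral closure commutes with polynomial extensions and with localization, so $\JJ'=\overline\II\OO_Y$ is the integral closure of $\II\OO_Y$.
In particular, $\delta H-E_{\JJ'}$ is nef and
$$
\big((\delta H-E_{\JJ'})^j\cdot H^{k-j}\big)=w_j\qquad\text{for }0\le j\le k.
$$

Let $\JJ/\JJ'$ be the largest subsheaf of $\OO_Y/\JJ'$ with finite support.
The integral closure of $\JJ$ agrees with $\JJ'$ outside a finite set, and so it equals $\JJ$.
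Each subvariety $Z\subset X$ of codimension $k$ pulls back to a reduced point $y\in Y$ of degree $\deg(Z)$ over $K$.
The map $\OO_{X,Z}\to\OO_{Y,y}$ is flat and its closed fiber is a field.
It follows that $\dim_K\mathrm H^0(Y,\JJ/\JJ')\ge a_k$.
Setting $P=\delta H-E_\JJ$, Lemma~\ref{lem_chain} gives
$$
(P^k)\ge w_k+a_k.
$$
For $k=1$ we have $\JJ=\OO_Y$ and $\deg(P)=\delta w_0$, which proves the first inequality.

Let $k\ge2$.
On a common blow-up, $P=(\delta H-E_{\JJ'})+B$, where $B$ is an effective Cartier divisor lying over a finite subset of $Y$.
Since $H$ is trivial on $B$, we get $(P^j\cdot H^{k-j})=w_j$ for $j<k$.
The class $P$ is nef.
Indeed, it is nonnegative on the curves that are contracted in $Y$, because $\OO(-E_\JJ)$ is relatively globally generated.
It is nonnegative on all other curves, because they are not contained in $B$.
Lemma~\ref{lem_hodge} now gives $w_{k-2}(w_k+a_k)\le w_{k-1}^2$.

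(ii) We may assume that $(a_1,\ldots,a_n)\neq\mathbf 0$.
Replace $\delta$ by $\delta+\epsilon$ with $\epsilon>0$.
Then all the $w_k$ are positive.
Set $\mu_0=0$ and $\mu_k=\delta+\epsilon-w_k/w_{k-1}$.
Part (i) gives $\mu_k-\mu_{k-1}\ge a_k/w_{k-1}$.
As in the proof of Theorem~\ref{thm_necessary}, Lemma~\ref{lem_compare} shows that $(a_1,\ldots,a_n)/\deg(X)$ is $(\delta+\epsilon,\ldots,\delta+\epsilon)$-admissible.
The corresponding numbers $\rho_k$ stay bounded as $\epsilon\to0$, and their limits along a subsequence satisfy Definition~\ref{def_adm} for $(\delta,\ldots,\delta)$.
\end{proof}

Theorem~\ref{thmC} is the case where $X=\PP^n$ and $\II$ is the base ideal of $\FF$, since then $w_k=d_{n-k}(\FF)$.

\begin{thebibliography}{99}

\bibitem{Aluffi} P.~Aluffi, \emph{Tensored Segre classes}, J. Pure Appl. Algebra \textbf{221} (2017), 1366--1382.

\bibitem{BayerMumford} D.~Bayer and D.~Mumford, \emph{What can be computed in algebraic geometry?}, Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ. Press, 1993, pp.~1--48.

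\bibitem{CEU} M.~Chardin, D.~Eisenbud, and B.~Ulrich, \emph{Hilbert series of residual intersections}, Compos. Math. \textbf{151} (2015), 1663--1687.

\bibitem{CidRuiz} Y.~Cid-Ruiz, \emph{Mixed multiplicities and projective degrees of rational maps}, J. Algebra \textbf{566} (2021), 136--162.

\bibitem{CEL} S.~D.~Cutkosky, L.~Ein, and R.~Lazarsfeld, \emph{Positivity and complexity of ideal sheaves}, Math. Ann. \textbf{321} (2001), 213--234.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{HHPS} A.~Hashemi, J.~Heintz, L.~M.~Pardo, and P.~Solern\'o, \emph{On B\'ezout inequalities for non-homogeneous polynomial ideals}, arXiv:1701.04341.

\bibitem{Huh} J.~Huh, \emph{Milnor numbers of projective hypersurfaces and the chromatic polynomial of graphs}, J. Amer. Math. Soc. \textbf{25} (2012), 907--927.

\bibitem{HunekeSwanson} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge Univ. Press, 2006.

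\bibitem{Lazard} D.~Lazard, \emph{Degree of a polynomial ideal and B\'ezout inequalities}, preprint, 2021, hal-02897419.

\bibitem{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Mondal} P.~Mondal, \emph{Breaking the symmetry in excess intersection and counting solutions of systems of polynomials}, arXiv:2502.18276.

\bibitem{ReevesStillman} A.~Reeves and M.~Stillman, \emph{Smoothness of the lexicographic point}, J. Algebraic Geom. \textbf{6} (1997), 235--246.

\bibitem{Rodriguez} J.~Rodriguez, \emph{Combinatorial excess intersection}, arXiv:1212.2249.

\bibitem{Vogel} W.~Vogel, \emph{Lectures on results on Bezout's theorem}, Tata Institute of Fundamental Research, Springer, 1984.

\bibitem{Watanabe} K.-i.~Watanabe, \emph{Chains of integrally closed ideals}, Contemp. Math. \textbf{331} (2003), 353--358.

\end{thebibliography}

\end{document}
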